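\documentclass[12pt]{amsart}
\usepackage[vmargin=1in,hmargin=1.2in]{geometry}
\usepackage{amsfonts, amssymb, amsmath, amsthm, mathtools}

\newcommand{\NN}{\mathbb N}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\begin{document}

\title[The sharpness of Wermer's theorem]
{Translation-modulation invariant spaces and the sharpness of Wermer's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the growth condition in Wermer's theorem on hyperinvariant subspaces cannot be weakened, even on Hilbert space. For every non-decreasing subadditive sequence $u$ with $\sum u(n)/n^{2}=\infty$ there is an invertible contraction $W$ on $L^{2}(\RR)$ that satisfies $\|W^{-n}\|\leq e^{u(n)}$, has the unit circle as its spectrum, and has no non-trivial hyperinvariant subspace. Up to a polynomial factor, the same holds for every quasianalytic two-sided growth rate, on every $L^{p}$ with $1\leq p<\infty$, and for one-parameter groups. We also prove that Levinson's condition is optimal in the theorem of Lyubich and Matsaev on operators with real spectrum. The examples come from translations on translation-modulation invariant spaces of vector-valued functions, whose weights alternate at random between two extremal ones.
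\end{abstract}

\maketitle

\section{Introduction}

In this article we determine which bounds on the powers of an invertible operator guarantee a hyperinvariant subspace when the spectrum has more than one point. We shall also answer the corresponding question for the resolvent of an operator with real spectrum.

Wermer's theorem \cite{Wermer}, in the form given in \cite{CF}, says that an invertible operator $W$ on a Banach space has a non-trivial hyperinvariant subspace if its spectrum is not a single point and
\begin{equation}\label{beurling}
\sum_{n\in\ZZ}\frac{\log^{+}\|W^{n}\|}{1+n^{2}}<\infty .
\end{equation}
Lyubich and Matsaev \cite{LM} obtained the same conclusion for operators with real spectrum whose resolvents obey Levinson's $\log\log$ condition. See \cite{LMF} for group representations and \cite{Atzmon} for versions involving individual orbits. The condition \eqref{beurling} is exactly what makes the associated Beurling algebra regular \cite{Beurling}, so it is the limit of the method of proof. It has remained an open question whether it is also the limit of the result. There was evidence to the contrary: hyperinvariant subspaces have been found for large classes of bilateral weighted shifts of quasianalytic growth \cite{Domar,EV}, and very recently for all Bishop operators \cite{GM,Tcaciuc}, including those out of reach of Davie's Beurling algebra method \cite{Davie}.

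The closest earlier work is the negative solution of the hyperinvariant subspace problem by OpenAI \cite{OA1,OA2}, see also M\"uller and Tomilov \cite{MT}. We owe to it the idea of working with measurable fields of weighted shifts and with operators that intertwine different fibres. The invariant subspace problem on Hilbert space has since been answered negatively as well \cite{ISP,QD,QLp}. The operators in \cite{OA1,OA2,QD,QLp} are quasinilpotent, so the spectral hypothesis of Wermer's theorem excludes them and their scalar translates. The reductions in \cite{FHOP} turn such examples into operators whose spectra have interior points; if these are invertible, their powers grow exponentially in some direction. We know of no earlier example, on any Banach space, with more than one spectral point and with growth close to \eqref{beurling}. Our proofs use none of these constructions.

We build our spaces in Section \ref{spaces}. They are vector-valued analogues of the translation-modulation invariant Banach spaces of Dimovski, Pilipovi\'c, Prangoski, and Vindas \cite{DPPV}. There, quasianalytic growth is allowed, and localization is replaced by the module structure over a Beurling algebra. In particular, compactness is obtained from convolution together with uniform decay, and the growth of the translations and modulations determines a minimal and a maximal space \cite[Propositions 3.2, 3.4, and 4.10]{DPPV}. We let a weight follow the minimal or the maximal weighted Lebesgue space on each of a sequence of scales, according to the toss of a coin. Changing one toss does not change the space as a set, so it cannot affect a hyperinvariant subspace. But one outcome forces the elements of the subspace to decay on that scale, and the other does the same for its annihilator. A compactness argument then produces zero divisors in a quasianalytic convolution class, which is impossible (Theorem \ref{transitive}).

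Section \ref{sharp} contains the main results. Let $u$ be non-decreasing and subadditive with $\sum u(n)/n^{2}=\infty$; for instance, $u(n)=n/\log(e+n)$. Theorem \ref{contraction} gives a weighted translation
\[
Wf(t)=\phi(t)f(t-1)\quad\mbox{on } L^{2}(\RR),\qquad \|W\|\leq 1,\quad \|W^{-n}\|\leq e^{u(n)},
\]
whose spectrum is the unit circle and which has no non-trivial hyperinvariant subspace. Theorem \ref{groups} and Corollary \ref{general} treat groups, all $L^{p}$ spaces with $1\leq p<\infty$, and two-sided growth rates without any regularity, at the price of a polynomial factor. In Section \ref{more} we deduce that the Lyubich--Matsaev theorem is optimal too. All these results concern hyperinvariant subspaces. Our operators do have ordinary invariant subspaces.

\section{Notation and Preliminaries}\label{notation}

All Banach spaces are complex and all operators are bounded. A closed subspace is non-trivial if it is neither $\{0\}$ nor the whole space. It is hyperinvariant for a commuting family of operators if it is invariant under each operator that commutes with every member of the family. We write $\TT$ for the unit circle.

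The letter $G$ stands for $\ZZ$ or $\RR^{d}$, with counting or Lebesgue measure $dt$; we put $d=1$ if $G=\ZZ$. For a function $f$ on $G$ we set $\check f(t)=f(-t)$, $T_{t}f(s)=f(s-t)$, and $M_{\xi}f(s)=e^{2\pi i\xi\cdot s}f(s)$, where $t\in G$ and $\xi\in\RR^{d}$. The Fourier transform is $\hat f(\xi)=\int_{G}f(t)e^{-2\pi i\xi\cdot t}dt$. The space $L^{r}_{\eta}$ has the norm $\|\eta f\|_{r}$. Throughout, $1\leq p<\infty$ and $q$ is the conjugate exponent.

By a \emph{gauge} on $G$ we mean a continuous function $v:G\to[0,\infty)$ with
\[
v(0)=0\quad\mbox{and}\quad v(s+t)\leq v(s)+v(t),\qquad s,t\in G.
\]
We put $v^{*}=\max\{v,\check v\}$ and call $v$ \emph{proper} if $v^{*}(t)\to\infty$ as $|t|\to\infty$. Gauges are uniformly continuous, but need not be even or monotone. For every invertible operator $W$, the sequence $\log^{+}\|W^{n}\|$ is a gauge on $\ZZ$.

A function $h:G\to\RR$ is \emph{$v$-moderate} if $h(0)=0$ and $h(s+t)-h(s)\leq v(t)$ for all $s,t\in G$. Then $h$ is continuous and $-h$ is $\check v$-moderate. Moreover, for $1\leq r\leq\infty$,
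\begin{equation}\label{module}
\|T_{t}f\|_{L^{r}_{e^{h}}}\leq e^{v(t)}\|f\|_{L^{r}_{e^{h}}}
\quad\mbox{and}\quad
\|\varphi*f\|_{L^{r}_{e^{h}}}\leq\|\varphi\|_{L^{1}_{e^{v}}}\|f\|_{L^{r}_{e^{h}}},
\end{equation}
so that $L^{r}_{e^{h}}$ is a convolution module over the Beurling algebra $L^{1}_{e^{v}}$. The functions $v$ and $-\check v$ are $v$-moderate, and each $v$-moderate $h$ satisfies $-\check v\leq h\leq v$. Hence
\begin{equation}\label{extremal}
L^{p}_{e^{v}}\subseteq L^{p}_{e^{h}}\subseteq L^{p}_{e^{-\check v}} .
\end{equation}
Observe that the dual of the maximal space in \eqref{extremal} is $L^{q}_{e^{\check v}}$, which, after a reflection, is again a minimal space.

We fix a sequence $\varphi_{1},\varphi_{2},\ldots$ of compactly supported continuous functions on $G$ such that the numbers
\[
N_{k}(f)=\max_{1\leq j\leq k}|(\varphi_{j}*f)(0)|,\qquad k\geq1,
\]
all vanish for $f\in L^{1}_{loc}(G)$ only if $f=0$ a.e. On $\ZZ$ one can take the unit masses, and on $\RR^{d}$ the tent functions with rational centres and radii.

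The two theorems whose sharpness is at issue read as follows.

\begin{theorem}\label{positive}
Let $W$ be an operator on a Banach space whose spectrum has more than one point. Each of the following conditions implies that $W$ has a non-trivial hyperinvariant subspace.
\begin{itemize}
\item[(i)] {\rm(\cite{Wermer}, \cite[Chapter 5]{CF})} $W$ is invertible and satisfies \eqref{beurling}.
\item[(ii)] {\rm(\cite{LM})} The spectrum of $W$ is real and $\|(W-\lambda)^{-1}\|\leq L(|\im\lambda|)$ for $0<|\im\lambda|\leq1$, where $L:(0,1]\to[e,\infty)$ is non-increasing and $\int_{0}^{1}\log\log L(y)dy<\infty$.
\end{itemize}
\end{theorem}

In Section \ref{sharp} we shall need two classical uniqueness theorems. The first is due to de Branges \cite[Theorem 63]{dB} and the second to Beurling, see \cite[Section VII.B.5]{Koosis}.

\begin{theorem}\label{uniqueness}\
\begin{itemize}
\item[(i)] Let $\kappa:\RR\to[0,\infty)$ be uniformly continuous with $\int_{\RR}\kappa(t)(1+t^{2})^{-1}dt=\infty$. If a complex measure $\mu$ on $\RR$ satisfies $\int e^{\kappa}d|\mu|<\infty$ and $\hat\mu$ vanishes on an interval, then $\mu=0$.
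\item[(ii)] Let $f\in\ell^{2}(\ZZ)$ satisfy $\sum_{n\geq1}n^{-2}\log\big(\sum_{j\leq-n}|f(j)|^{2}\big)=-\infty$. If $\hat f$ vanishes on a set of positive measure, then $f=0$.
\end{itemize}
\end{theorem}

\section{Translation-modulation invariant spaces with alternating weights}\label{spaces}

In this section we attach a space of vector-valued functions to a gauge and a sequence of scales. We then give a condition on the gauge under which the scales can be chosen so that the translations have no hyperinvariant subspace.

Let $X$ be the set of all sequences $x=(x_{k})_{k\geq1}$ of zeros and ones, and let $m$ be the fair coin-tossing measure on $X$. The map $\gamma_{k}:X\to X$ changes the $k$-th coordinate and leaves the others fixed. It is an involution that preserves $m$.

\begin{definition}\label{defspace}
Let $v$ be a gauge on $G$ and let $\mathbf a=(a_{k})_{k\geq0}$ be an increasing unbounded sequence with $a_{0}=0$. For $k\geq1$ and $r\geq0$ set
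\[
c_{k}(r)=\min\{r,a_{k}\}-\min\{r,a_{k-1}\},
\]
and for $x\in X$ and $t\in G$ set
\begin{equation}\label{hx}
h_{x}(t)=\sum_{k=1}^{\infty}\Big(x_{k}\,c_{k}(v(t))-(1-x_{k})\,c_{k}(\check v(t))\Big).
\end{equation}
The Banach space $E^{p}(v,\mathbf a)$ consists of the measurable functions $F$ on $X\times G$ with
\[
\|F\|=\Big(\int_{X}\int_{G}|e^{h_{x}(t)}F(x,t)|^{p}\,dt\,dm(x)\Big)^{1/p}<\infty.
\]
\end{definition}

The sum in \eqref{hx} is locally finite, so $h_{x}(t)$ is continuous in $(x,t)$. Since $\sum_{k}c_{k}(r)=r$, the constant sequences $x=(1,1,\ldots)$ and $x=(0,0,\ldots)$ give the two extremal weights of \eqref{extremal}. We write $F_{x}=F(x,\cdot)$ and let $T_{t}$ and $M_{\xi}$ act on the second variable. The dual of $E^{p}(v,\mathbf a)$ consists of the functions $\Gamma$ such that $e^{-h_{x}(t)}\Gamma(x,t)$ belongs to $L^{q}(X\times G)$, with the pairing $\iint F\,\Gamma\,dt\,dm$.

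\begin{proposition}\label{basic}
Let $E=E^{p}(v,\mathbf a)$.
\begin{itemize}
\item[(i)] Each $h_{x}$ is $2v$-moderate. The translations form a strongly continuous group on $E$ with $\|T_{t}\|\leq e^{2v(t)}$, and the modulations are isometries.
\item[(ii)] For $\beta\in L^{\infty}(X)$ and $k\geq1$, the operators
\[
D_{\beta}F(x,t)=\beta(x)F(x,t)\quad\mbox{and}\quad R_{k}F(x,t)=F(\gamma_{k}x,t)
\]
are bounded on $E$ and commute with all translations.
\item[(iii)] If $v(t)=o(|t|)$ as $|t|\to\infty$, then the spectrum of $T_{t}$ on $E$ is $\TT$ for each $t\neq0$.
\end{itemize}
\end{proposition}

\begin{proof}
We have $h_{x}=\Phi\circ v-\Psi\circ\check v$, where $\Phi=\sum_{k}x_{k}c_{k}$ and $\Psi=\sum_{k}(1-x_{k})c_{k}$ are non-decreasing, $1$-Lipschitz, and vanish at $0$. From $v(s+t)\leq v(s)+v(t)$ and $\check v(s)\leq\check v(s+t)+v(t)$ we get
\[
\Phi(v(s+t))-\Phi(v(s))\leq v(t)\quad\mbox{and}\quad\Psi(\check v(s))-\Psi(\check v(s+t))\leq v(t).
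\]
Thus $h_{x}$ is $2v$-moderate, and the bound for $T_{t}$ follows from \eqref{module}. Translations are strongly continuous on each $L^{p}_{e^{h_{x}}}$, hence on $E$ by dominated convergence. This proves (i).

For (ii), only the boundedness of $R_{k}$ requires a comment. It holds because $\gamma_{k}$ preserves $m$ and
\begin{equation}\label{flip}
|h_{x}-h_{\gamma_{k}x}|=c_{k}\circ v+c_{k}\circ\check v\leq2(a_{k}-a_{k-1}).
\end{equation}

Under the assumption in (iii), both $T_{t}$ and $T_{-t}$ have spectral radius at most $1$, so the spectrum of $T_{t}$ is a non-empty subset of $\TT$. It is invariant under all rotations, since $M_{\xi}T_{t}M_{-\xi}=e^{2\pi i\xi\cdot t}T_{t}$.
\end{proof}

The condition that we shall impose on the gauge concerns the minimal spaces only.

\begin{definition}\label{defU}
A gauge $v$ has the property $(U_{p})$ if, for continuous functions $f\in L^{p}_{e^{v}}$ and $g\in L^{q}_{e^{v}}$, the relation $f*g=0$ implies $f=0$ or $g=0$.
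\end{definition}

The convolution exists everywhere by H\"older's inequality, since $v\geq0$. Our next result shows that $(U_{p})$ can already be seen on a finite scale, whatever the weights do beyond that scale. The compactness argument resembles that of \cite[Proposition 3.4]{DPPV}.

\begin{proposition}\label{finitescale}
Let $v$ be a proper gauge with the property $(U_{p})$, and let $a\geq0$ and $k\geq1$. Every sufficiently large $b$ has the following property. Suppose that $h$ and $h'$ are $2v$-moderate and satisfy
\begin{align}
&h\geq v-2a\quad\mbox{and}\quad -h'\geq\check v-2a&&\mbox{on }\{v^{*}\leq b\},\label{inside}\\
&h-h'\geq\min\{v^{*},b\}-a&&\mbox{on }G.\label{outside}
\end{align}
If $\|e^{h}f\|_{p}\leq k$, $\|e^{-h'}g\|_{q}\leq k$, and
\begin{equation}\label{orth}
\int_{G}f(s-t)g(s)\,ds=0\qquad\mbox{for all }t\in G,
\end{equation}
then $N_{k}(f)<1/k$ or $N_{k}(g)<1/k$.
\end{proposition}

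\begin{proof}
Note first that \eqref{module}, \eqref{outside}, and H\"older's inequality give
\begin{equation}\label{tail}
\int_{\{v^{*}\geq R\}}|f(s-t)g(s)|\,ds\leq e^{2v(t)+a-R}\,\|e^{h}f\|_{p}\,\|e^{-h'}g\|_{q},\qquad 0\leq R\leq b,
\end{equation}
for arbitrary measurable $f$ and $g$. In particular, the integrals in \eqref{orth} converge absolutely, with a bound that is locally uniform in $t$.

Assume that the assertion is false. There are then $b_{n}\to\infty$ and $h_{n},h_{n}',f_{n},g_{n}$ that satisfy the hypotheses with $b=b_{n}$, but have $N_{k}(f_{n})\geq1/k$ and $N_{k}(g_{n})\geq1/k$. After passing to a subsequence, we find fixed indices $i,j\leq k$ such that the functions
\[
\tilde f_{n}=\varphi_{i}*f_{n}\quad\mbox{and}\quad\tilde g_{n}=\varphi_{j}*g_{n}
\]
have modulus at least $1/k$ at the origin. By \eqref{module}, there is a constant $C$, independent of $n$, with
\begin{equation}\label{bounds}
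\|e^{h_{n}}\tilde f_{n}\|_{p}\leq C\quad\mbox{and}\quad\|e^{-h_{n}'}\tilde g_{n}\|_{q}\leq C.
\end{equation}
By Fubini's theorem, the pair $\tilde f_{n},\tilde g_{n}$ still satisfies \eqref{orth}.

Since $|h_{n}|\leq2v^{*}$ and $|h_{n}'|\leq2v^{*}$, the sequences $(f_{n})$ and $(g_{n})$ are bounded in $L^{1}_{loc}$. Hence $(\tilde f_{n})$ and $(\tilde g_{n})$ are bounded and equicontinuous on compact sets. By the Arzel\`a--Ascoli theorem we may assume that they converge locally uniformly to continuous functions $f$ and $g$. Neither limit vanishes at $0$.

The sets $K_{R}=\{v^{*}\leq R\}$ are compact, because $v$ is proper, and they exhaust $G$. When $b_{n}\geq R$, \eqref{inside} and \eqref{bounds} bound the norm of $e^{v}\tilde f_{n}$ in $L^{p}(K_{R})$ and that of $e^{\check v}\tilde g_{n}$ in $L^{q}(K_{R})$ by $Ce^{2a}$. Letting first $n\to\infty$ and then $R\to\infty$, we obtain $f\in L^{p}_{e^{v}}$ and $\check g\in L^{q}_{e^{v}}$. For $b_{n}\geq R$ we also have, by \eqref{orth}, \eqref{tail}, and \eqref{bounds},
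\[
\Big|\int_{K_{R}}\tilde f_{n}(s-t)\tilde g_{n}(s)\,ds\Big|\leq C^{2}e^{2v(t)+a-R}.
\]
Taking the limits in the same order yields
\[
(f*\check g)(-t)=\int_{G}f(s-t)g(s)\,ds=0,\qquad t\in G.
\]
This contradicts $(U_{p})$.
\end{proof}

We can now choose the scales.

\begin{theorem}\label{transitive}
Let $v$ be a proper gauge with the property $(U_{p})$. There is a sequence $\mathbf a$ such that no non-trivial closed subspace of $E^{p}(v,\mathbf a)$ is invariant under all the operators $T_{t}$, $D_{\beta}$, and $R_{k}$. Consequently, neither the translation group of $E^{p}(v,\mathbf a)$ nor any single translation has a non-trivial hyperinvariant subspace.
\end{theorem}

\begin{proof}
Put $a_{0}=0$. Given $a_{k-1}$, choose $a_{k}\geq a_{k-1}+1$ so that Proposition \ref{finitescale} holds for $k$, $a=a_{k-1}$, and $b=a_{k}$.

Let $x,y\in X$ differ only in the $k$-th coordinate, with $x_{k}=1$ and $y_{k}=0$. We claim that $h=h_{x}$ and $h'=h_{y}$ satisfy \eqref{inside} and \eqref{outside} for these $a$ and $b$. On $\{v^{*}\leq a_{k}\}$, the terms of \eqref{hx} with index larger than $k$ vanish, and those with index smaller than $k$ have a sum of modulus at most $a_{k-1}$. On this set we therefore have
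\[
h_{x}\geq c_{k}\circ v-a_{k-1}\geq v-2a_{k-1}\quad\mbox{and}\quad-h_{y}\geq c_{k}\circ\check v-a_{k-1}\geq\check v-2a_{k-1}.
\]
On all of $G$,
\[
h_{x}-h_{y}=c_{k}\circ v+c_{k}\circ\check v\geq c_{k}\circ v^{*}\geq\min\{v^{*},a_{k}\}-a_{k-1}.
\]
This proves the claim.

Suppose now that $V$ is a non-trivial closed subspace invariant under all $T_{t}$, $D_{\beta}$, and $R_{k}$. Pick a non-zero $F\in V$ and a non-zero $\Gamma$ in the annihilator of $V$, and fix Borel representatives. The sets $Y=\{x:F_{x}\neq0\}$ and $Z=\{x:\Gamma_{x}\neq0\}$ have positive measure. The union of the images of $Y$ under the finite products of the maps $\gamma_{k}$ is a tail event, so it has measure $1$ by Kolmogorov's zero-one law. After applying finitely many operators $R_{k}$ to $F$, we may thus assume that $m(Y\cap Z)>0$.

The functional $\Gamma$ vanishes at $D_{\beta}T_{t}R_{k}F$ for every $\beta\in L^{\infty}(X)$. Hence, for fixed $k$ and $t$,
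\begin{equation}\label{fibre}
\int_{G}F_{\gamma_{k}y}(s-t)\,\Gamma_{y}(s)\,ds=0
\end{equation}
for almost every $y\in X$. For almost every $y$ we also have $\Gamma_{y}\in L^{q}_{e^{-h_{y}}}$ and, by \eqref{flip}, $F_{\gamma_{k}y}\in L^{p}_{e^{h_{y}}}$; the integral in \eqref{fibre} is then continuous in $t$. Using a countable dense subset of $G$, we obtain a set $X_{0}$ of full measure such that \eqref{fibre} holds for all $y\in X_{0}$, $k\geq1$, and $t\in G$.

For an integer $l\geq1$, let $B_{l}$ be the set of those $x\in X_{0}$ for which
\[
\|e^{h_{x}}F_{x}\|_{p}\leq l,\quad\|e^{-h_{x}}\Gamma_{x}\|_{q}\leq l,\quad N_{l}(F_{x})\geq1/l,\quad N_{l}(\Gamma_{x})\geq1/l.
\]
These sets are measurable and increasing, and they cover $Y\cap Z$ up to a null set. Fix $l$ with $m(B_{l})>0$. Since $B_{l}$ can be approximated in measure by sets that depend on finitely many coordinates, $m(B_{l}\cap\gamma_{k}B_{l})\to m(B_{l})$ as $k\to\infty$. So there are $k\geq l$ and two points $x,y\in B_{l}\subseteq B_{k}$ that differ only in the $k$-th coordinate. We label them so that $x_{k}=1$ and $y_{k}=0$.

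The functions $f=F_{x}$ and $g=\Gamma_{y}$ satisfy $\|e^{h_{x}}f\|_{p}\leq k$ and $\|e^{-h_{y}}g\|_{q}\leq k$, and \eqref{fibre} says that they satisfy \eqref{orth}. Moreover, $N_{k}(f)\geq1/k$ and $N_{k}(g)\geq1/k$. In view of the claim, this contradicts the choice of $a_{k}$. Hence no such $V$ exists. The last assertion follows because all the operators $T_{t}$, $D_{\beta}$, and $R_{k}$ commute with every translation.
\end{proof}

We close the section with three remarks on these spaces.

\begin{remark}\label{line}
For $G=\ZZ$, the operator $T_{1}$ is a weighted translation on the line. Let $x(s)\in X$ be the sequence of binary digits of $s\in[0,1)$. The formula $JF(n+s)=e^{h_{x(s)}(n)}F(x(s),n)$ defines an isometry of $E^{p}(v,\mathbf a)$ onto $L^{p}(\RR)$, and
\[
JT_{1}J^{-1}f(t)=\phi(t)f(t-1),\qquad\phi(n+s)=\exp\big(h_{x(s)}(n)-h_{x(s)}(n-1)\big).
\]
By Proposition \ref{basic} (i), $e^{-2v(-1)}\leq\phi\leq e^{2v(1)}$. In particular, this operator is a lattice automorphism of $L^{p}(\RR)$.
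\end{remark}

\begin{remark}
The gauge $v(n)=|n|$ on $\ZZ$ has the property $(U_{p})$ for every $p$, since the Fourier transforms involved are real analytic. So the present section alone yields an operator on Hilbert space without non-trivial hyperinvariant subspaces. The deeper results of Theorem \ref{uniqueness} are needed only to lower the growth.
\end{remark}

\begin{remark}\label{converse}
Some condition like $(U_{p})$ is necessary in Theorem \ref{transitive}. Suppose that $\varphi*\psi=0$ for two non-zero elements of $L^{1}_{e^{2v}}$. The strong integrals $\int\varphi(t)T_{t}dt$ and $\int\psi(t)T_{t}dt$ define operators on $E^{p}(v,\mathbf a)$ whose product is zero. Both are non-zero, as one sees by applying them to compactly supported continuous functions of $t$ alone. The kernel of the first one is then a non-trivial hyperinvariant subspace for the translation group.
\end{remark}

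\section{Sharpness of Wermer's theorem}\label{sharp}

We apply in this section Theorem \ref{transitive} to gauges of quasianalytic growth.

\subsection{Quasianalytic gauges}
Call a gauge $w$ on $G$ \emph{quasianalytic} if
\begin{equation}\label{qa}
\int_{G}\frac{w(t)}{(1+|t|)^{d+1}}\,dt=\infty
\end{equation}
and if, in case $d\geq2$, it has the form $w(t)=u(|t|)$ with $u$ non-decreasing. No regularity is required when $d=1$.

\begin{proposition}\label{gauges}
Let $w$ be a quasianalytic gauge on $G$.
\begin{itemize}
\item[(i)] There is a quasianalytic gauge $w_{0}\leq w$ with $w_{0}(t)=o(|t|)$ as $|t|\to\infty$.
\item[(ii)] The gauge $v(t)=\frac12w(t)+(d+1)\log(1+|t|)$ is proper and has the property $(U_{p})$ for every $1\leq p<\infty$.
\item[(iii)] If $G=\ZZ$ and $w(n)=0$ for $n\geq0$, then $v=\frac12w$ is proper and has the property $(U_{2})$.
\end{itemize}
\end{proposition}

\begin{proof}
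(i) The function $\ell(r)=r/\log(e+r)$ is increasing and subadditive on $[0,\infty)$, it satisfies $\ell(r)\leq r$, and $\int_{1}^{\infty}\ell(r)r^{-2}dr=\infty$. Let $d=1$. By subadditivity, $w(\pm t)/t$ converges to $c_{\pm}=\inf_{t>0}w(\pm t)/t$ as $t\to+\infty$. If both limits are zero, take $w_{0}=w$. If $c_{\pm}>0$ for one of the signs, take $w_{0}(t)=c_{\pm}\ell(\max\{\pm t,0\})$ with that sign. For $d\geq2$, put $c=\lim_{r\to\infty}u(r)/r$ and take $w_{0}=w$ if $c=0$, and $w_{0}(t)=c\,\ell(|t|)$ otherwise.

(ii) Clearly $v$ is a proper gauge. Since $(1+|t|)^{-d-1}$ belongs to $L^{1}\cap L^{\infty}$, we have $L^{r}_{e^{v}}\subseteq L^{1}_{e^{w/2}}$ for $1\leq r\leq\infty$. Let $f,g\in L^{1}_{e^{w/2}}$ satisfy $f*g=0$ and $g\neq0$. Then $\hat f$ vanishes on the non-empty open set where $\hat g\neq0$. If $G=\RR$, Theorem \ref{uniqueness} (i) with $\kappa=w/2$ gives $f=0$. If $G=\ZZ$, we apply that theorem to $\mu=\sum f(n)\delta_{n}$ and to the piecewise linear interpolant $\kappa$ of $w/2$, which is Lipschitz.

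Let $d\geq2$ and let $\hat f$ vanish near $\xi_{0}$. For a unit vector $\theta$, let $\mu$ be the image of the measure $e^{-2\pi i\xi_{0}\cdot t}f(t)dt$ under the map $t\mapsto\theta\cdot t$. Then $\hat\mu(s)=\hat f(\xi_{0}+s\theta)$ vanishes near $s=0$. The function $\kappa(s)=u(|s|)/2$ is a gauge on $\RR$. It satisfies the hypothesis of Theorem \ref{uniqueness} (i), by \eqref{qa} in polar coordinates, and $\int e^{\kappa}d|\mu|<\infty$ because $u$ is non-decreasing. Thus $\hat f$ vanishes on every line through $\xi_{0}$, so $f=0$.

(iii) The sequence $u(n)=w(-n)$, $n\geq0$, is non-decreasing, since $w(-n)\leq w(-n-1)+w(1)$ and $w(1)=0$. As $\sum u(n)/n^{2}=\infty$, it tends to infinity, and so $v$ is proper. For $f\in L^{2}_{e^{v}}$ we have
\[
\sum_{j\leq-n}|f(j)|^{2}\leq e^{-u(n)}\|f\|_{L^{2}_{e^{v}}}^{2},\qquad n\geq1.
\]
By Theorem \ref{uniqueness} (ii), $\hat f\neq0$ almost everywhere unless $f=0$. If $f,g\in L^{2}_{e^{v}}$ and $f*g=0$, then all Fourier coefficients of the integrable periodic function $\hat f\hat g$ vanish. Hence $\hat f\hat g=0$ almost everywhere, and $f=0$ or $g=0$.
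\end{proof}

\subsection{Operators and groups without hyperinvariant subspaces}
We begin with contractions on Hilbert space. For an invertible contraction $W$, the sequence $\log\|W^{-n}\|$, $n\geq0$, is non-decreasing and subadditive, so the assumptions on $u$ below cover every growth rate that can occur.

\begin{theorem}\label{contraction}
Let $u(n)$, $n\geq0$, be a non-decreasing subadditive sequence with $u(0)=0$. The following statements are equivalent:
\begin{itemize}
\item[(i)] $\sum_{n\geq1}u(n)/n^{2}<\infty$.
\item[(ii)] Every invertible contraction $W$ on a Hilbert space that has more than one point in its spectrum and satisfies $\|W^{-n}\|\leq e^{u(n)}$, $n\geq1$, has a non-trivial hyperinvariant subspace.
\end{itemize}
If {\rm(i)} fails, then {\rm(ii)} fails for an operator $Wf(t)=\phi(t)f(t-1)$ on $L^{2}(\RR)$, with $e^{-u(1)}\leq\phi\leq1$, whose spectrum is $\TT$.
\end{theorem}

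\begin{proof}
That (i) implies (ii) is Theorem \ref{positive} (i). Assume that (i) fails. Then $w(n)=u(\max\{-n,0\})$ is a quasianalytic gauge on $\ZZ$. Let $w_{0}\leq w$ be given by Proposition \ref{gauges} (i). It vanishes for $n\geq0$, so $v=w_{0}/2$ is proper and has the property $(U_{2})$, by Proposition \ref{gauges} (iii). Theorem \ref{transitive} provides a sequence $\mathbf a$ such that $T_{1}$ has no non-trivial hyperinvariant subspace on the Hilbert space $E^{2}(v,\mathbf a)$. By Proposition \ref{basic}, the spectrum of $T_{1}$ is $\TT$, and
\[
\|T_{1}\|\leq e^{2v(1)}=1,\qquad\|T_{1}^{-n}\|\leq e^{2v(-n)}\leq e^{u(n)},\quad n\geq1.
\]
It remains to transfer $T_{1}$ to $L^{2}(\RR)$ as in Remark \ref{line}.
\end{proof}

Since $u$ may be replaced by $\varepsilon u$, the weight $\phi$ can be taken uniformly as close to $1$ as we please. We now turn to arbitrary quasianalytic gauges and exponents.

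\begin{theorem}\label{groups}
Let $w$ be a quasianalytic gauge on $G$ and let $1\leq p<\infty$. There is a space $E=E^{p}(v,\mathbf a)$, isometric to $L^{p}(X\times G)$, on which the modulations are isometries and the translations form a strongly continuous group with
\begin{equation}\label{growth}
\|T_{t}\|\leq(1+|t|)^{2d+2}e^{w(t)},\qquad t\in G,
\end{equation}
such that this group has no non-trivial hyperinvariant subspace. Moreover, each $T_{t}$ with $t\neq0$ has spectrum $\TT$ and no non-trivial hyperinvariant subspace.
\end{theorem}

\begin{proof}
Take $w_{0}\leq w$ from Proposition \ref{gauges} (i) and put
\[
v(t)=\tfrac12w_{0}(t)+(d+1)\log(1+|t|).
\]
Then $v(t)=o(|t|)$, and $v$ is proper and has the property $(U_{p})$ by Proposition \ref{gauges} (ii). Choose $\mathbf a$ by Theorem \ref{transitive} and apply Proposition \ref{basic}.
\end{proof}

Together with Theorem \ref{positive} (i) and Remark \ref{line}, the case $G=\ZZ$ gives the following characterization.

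\begin{corollary}\label{general}
Let $w$ be any gauge on $\ZZ$ and let $1\leq p<\infty$. The following statements are equivalent:
\begin{itemize}
\item[(i)] $\sum_{n\in\ZZ}w(n)/(1+n^{2})<\infty$.
\item[(ii)] Every invertible operator $W$ on $L^{p}(\RR)$ that has more than one point in its spectrum and satisfies $\|W^{n}\|\leq(1+|n|)^{4}e^{w(n)}$, $n\in\ZZ$, has a non-trivial hyperinvariant subspace.
\end{itemize}
If {\rm(i)} fails, then {\rm(ii)} fails for a lattice automorphism of $L^{p}(\RR)$ with spectrum $\TT$.
\end{corollary}

\begin{remark}
The polynomial factor has no effect on \eqref{beurling}, and in the usual cases it is not needed. If $w(t)/\log|t|\to\infty$ as $|t|\to\infty$, an application of Theorem \ref{groups} to $w/2$ replaces \eqref{growth} by $\|T_{t}\|\leq Ce^{w(t)}$. If $G=\ZZ$, $p=2$, and both $w(n)$ and $w(-n)$ are non-decreasing for $n\geq0$, the factor can be omitted from Corollary \ref{general}. Indeed, when (i) fails, one of these two sequences violates condition (i) of Theorem \ref{contraction}, and we take the contraction obtained there or its inverse. We do not know whether the factor can be omitted for every gauge.
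\end{remark}

\section{More on sharpness: operators with real spectrum}\label{more}

Theorem \ref{contraction} also shows that Levinson's condition in Theorem \ref{positive} (ii) cannot be relaxed. Some negative power of $|\im\lambda|$ has to appear in the statement below, since the resolvent of an operator with spectrum $[-1,1]$ is at least as large as $|\im\lambda|^{-1}$ when $|\operatorname{Re}\lambda|\leq1$.

\begin{theorem}\label{levinson}
Let $L:(0,1]\to[e,\infty)$ be non-increasing. The following statements are equivalent:
\begin{itemize}
\item[(i)] $\int_{0}^{1}\log\log L(y)\,dy<\infty$.
\item[(ii)] Every operator $A$ on a Hilbert space whose spectrum is real and has more than one point, and which for some $C>0$ satisfies
\begin{equation}\label{resolvent}
\|(A-\lambda)^{-1}\|\leq C\,\frac{L(|\im\lambda|)}{|\im\lambda|^{2}},\qquad0<|\im\lambda|\leq1,
\end{equation}
has a non-trivial hyperinvariant subspace.
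\end{itemize}
If {\rm(i)} fails, then {\rm(ii)} fails for an operator with spectrum $[-1,1]$.
\end{theorem}

\begin{proof}
If $L$ satisfies (i), so does $Cy^{-2}L(y)$ for $C\geq1$, and (ii) follows from Theorem \ref{positive} (ii). Assume that (i) fails. Put $u(0)=0$ and
\[
u(n)=\inf_{0<y\leq1}\Big(\log L(y)+\frac{ny}{4}\Big),\qquad n\geq1.
\]
This sequence is non-decreasing. It is subadditive because $u(n)/n$ is non-increasing.

The set of $y\in(0,1]$ with $\log L(y)\geq n$ is empty or an interval with left endpoint $0$; let $y_{n}$ be its length. For $y<y_{n}$ we have $\log L(y)\geq n\geq ny_{n}/4$, and for $y\geq y_{n}$ we have $ny/4\geq ny_{n}/4$. Thus $u(n)\geq ny_{n}/4$, and
\[
4\sum_{n\geq1}\frac{u(n)}{n^{2}}\geq\sum_{n\geq1}\frac{y_{n}}{n}=\int_{0}^{1}\sum_{1\leq n\leq\log L(y)}\frac1n\,dy\geq\int_{0}^{1}\log\log L(y)\,dy=\infty.
\]

Let $W$ be the contraction that Theorem \ref{contraction} provides for this $u$, and set
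\[
A=\tfrac12(W+W^{-1}).
\]
The spectrum of $A$ is $[-1,1]$, by the spectral mapping theorem. Each operator that commutes with $W$ commutes with $A$. Hence a hyperinvariant subspace for $A$ is hyperinvariant for $W$, and so it is trivial.

It remains to verify \eqref{resolvent}. Let $y=|\im\lambda|\in(0,1]$ and write $\lambda=\frac12(z+z^{-1})$ with $|z|=e^{-s}$ and $s>0$. Then $\sinh s\geq y\geq\sinh(y/2)$, so $s\geq y/2$. Since $W$ is a contraction,
\[
\|(W-z^{-1})^{-1}\|\leq\frac{1}{e^{s}-1}\leq\frac2y.
\]
The definition of $u$ gives $\|W^{-n}\|\leq L(y)e^{ny/4}$ for $n\geq1$, whence
\[
\|(W-z)^{-1}\|=\Big\|\sum_{n\geq0}z^{n}W^{-n-1}\Big\|\leq L(y)\,e^{y/4}\sum_{n\geq0}e^{-ny/4}\leq C'\,\frac{L(y)}{y}
\]
with an absolute constant $C'$. These two estimates and the identity
\[
(A-\lambda)^{-1}=2W(W-z)^{-1}(W-z^{-1})^{-1}
\]
prove \eqref{resolvent}.
\end{proof}

\end{document}
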